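\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\lst}{last}
\DeclareMathOperator{\nxt}{next}
\newcommand{\known}{\mathcal{N}}
\newcommand{\alg}{\mathcal{A}}

\title{A cube-root subexponential lower bound\\ for abstract optimisation problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
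In an abstract optimisation problem (AOP), the subsets of an $n$-element set are totally ordered, and the task is to find the best one.
The order is accessed through an oracle which, for sets $F \subseteq G$, returns a subset of $G$ that is better than $F$ if there is one.
G\"artner [SIAM J.\ Comput.\ 1995] showed that deterministic algorithms need $2^n - 1$ queries, whereas $2^{\mathcal{O}(\sqrt n)}$ queries suffice in expectation with randomisation.
This left open whether a randomised algorithm can solve every AOP with polynomially many queries.

We show that it cannot.
Our instances are trees in which most subtrees are locked by random sets of elements.
The locks high in the tree are harder to open than those below them, so that an algorithm has to work through one subtree before it finds the next one.

This gives a lower bound of $2^{\Omega(n^{1/3})}$ queries for every randomised algorithm.
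We work with the more general setting in which all good sets have at most $d$ elements.
For every fixed $d$, we determine the randomised query complexity to be $(\log n)^{d \pm o(1)}$.
\end{abstract}

\noindent\textbf{Keywords.} Abstract optimisation problems, randomised algorithms, query complexity, lower bounds, subexponential-time algorithms

\section{Introduction}
\label{sec:introduction}

The subexponential algorithms for linear programming of Kalai~\cite{Kalai1992} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW1996} use very little about linear programs.
G\"artner~\cite{Gartner1995} isolated a framework which assumes almost nothing and still admits such an algorithm.
An \emph{abstract optimisation problem}, or AOP, consists of a set $H$ of $n$ elements, an arbitrary total order on the subsets of~$H$, and an oracle.
Given sets $F \subseteq G \subseteq H$, the oracle either confirms that $F$ is the best subset of $G$, or it returns some better subset of $G$.
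The task is to find the best subset of $H$.

For an example, let $H$ be a set of points, and rank the affinely independent subsets by the radii of their smallest enclosing balls, larger radii being better.
An oracle call is then one improvement step within the subproblem $G$.
G\"artner used AOPs to obtain the first subexponential bounds, in the arithmetic model, for smallest enclosing balls and for the distance between two polytopes.

The oracle may improve by very little, so calling it repeatedly with $G = H$ can take exponentially many steps.
In fact, every deterministic algorithm needs $2^n - 1$ queries in the worst case~\cite{Gartner1995}.
The main result of G\"artner is a randomised algorithm that needs only $e^{2\sqrt n + \mathcal{O}(n^{1/4} \ln n)}$ queries in expectation.
With so large a gap between deterministic and randomised algorithms, it is natural to ask whether randomisation brings the number of queries down to a polynomial.

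To our knowledge, no superpolynomial lower bound for arbitrary randomised algorithms has been published.
The known bounds of this size concern particular algorithms.
Matou\v{s}ek~\cite{Matousek1994} showed that the algorithm of~\cite{MSW1996} is subexponentially slow on abstract instances, Matou\v{s}ek and Szab\'o~\cite{MS2006} did the same for the pivot rule \textsc{Random Edge}, and Friedmann, Hansen and Zwick~\cite{FHZ2011} proved such bounds on actual linear programs.
For the related acyclic unique sink orientations, Schurr and Szab\'o~\cite{SS2004} gave an almost quadratic bound against all deterministic algorithms.

The question has gained interest with the recently announced strongly polynomial algorithm for linear programming~\cite{OpenAI2026}, whose central step has been explained by Fearnley~\cite{Fearnley2026}.
That algorithm works with the numerical structure of its input.
A fast algorithm for AOPs would show that improvement steps on subproblems are enough.

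\subsection{Our contributions}
Our main contribution is a subexponential lower bound that holds for all randomised algorithms.
An AOP has \emph{dimension at most $d$} if every set with more than $d$ elements is worse than the empty set.
We denote by $R(n, d)$ the least number of queries with which a randomised algorithm solves every AOP on $n$ elements of dimension at most $d$ with probability at least $1/2$.
Thus $R(n, n)$ is the complexity of general AOPs.
Only queries are counted, and time and memory are unlimited.

\begin{theorem}
\label{thm:main}
For all sufficiently large $d$ and all $n$ with $1 \le \log(n/d) \le d^2$,
\begin{equation*}
  R(n, d) \ge 2^{\left\lfloor \frac12 (d \cdot \log(n/d))^{1/3} \right\rfloor} - 2\enspace.
\end{equation*}
In particular, every randomised algorithm for AOPs on $n$ elements needs $2^{\Omega(n^{1/3})}$ queries.
\end{theorem}

Theorem~\ref{thm:main} rules out polynomial and quasi-polynomial algorithms, and together with G\"artner's algorithm it gives $R(n, n) = 2^{n^{\Theta(1)}}$.
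It does not determine the exponent, which lies between $1/3$ and~$1/2$.
We also do not claim that our instances satisfy the locality axiom of LP-type problems~\cite{MSW1996}.

Our second contribution concerns small dimensions, where the same construction is almost tight.

\begin{theorem}
\label{thm:small}
For all sufficiently large $n$ and all $d$ with $1 \le d \le (\log n)^{1/3}$,
\begin{equation*}
  \left(\frac{\log n}{16 d^2 \cdot \log\log n}\right)^{d} \le R(n, d) \le 2 \cdot \bigl(4d \cdot \lceil \log(n + 1) \rceil\bigr)^{d}\enspace.
\end{equation*}
In particular, $R(n, d) = (\log n)^{\Theta(d)}$ in this range, and $R(n, d) = (\log n)^{d \pm o(1)}$ for every fixed $d$.
\end{theorem}

The upper bound is the randomised incremental method of Seidel~\cite{Seidel1991} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW1996}, sped up by binary search.
The lower bound shows that its loss of a logarithmic factor per dimension is essentially unavoidable.

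\subparagraph*{Paper outline.}
Section~\ref{sec:overview} describes the construction informally.
Section~\ref{sec:preliminaries} fixes notation and defines AOPs.
Section~\ref{sec:trees} defines key trees and the AOPs that they induce.
Section~\ref{sec:events} shows that two bad events are unlikely, and Section~\ref{sec:counting} counts the queries in their absence.
Section~\ref{sec:algorithm} gives the algorithm for small dimensions.
Section~\ref{sec:proof} proves both theorems.

\section{Overview}
\label{sec:overview}

The good sets of our instances form a long sequence, in which later sets are better.
On the query $(F, G)$, the oracle returns the first set after $F$ that is contained in $G$.
With $G = H$, an algorithm advances by a single position.
To advance faster, it has to choose a set $G$ which contains no set of the near future, but still contains one of the far future.
If the sets were independent and random, a random $G$ of the right size would do this.
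Our goal is a sequence in which every set $G$ that the algorithm can find loses the far future before it loses the near future.

\subparagraph*{Keys.}
The sequence is built recursively.
An instance of height $j$ begins with an instance of height $j - 1$, and it continues with a fresh instance of height $j - 1$ to all of whose sets we add a \emph{key} of~$s$ random elements.
The second instance is visible only to queries that contain the key.
Placing a fresh instance where the previous one ends is a familiar step in lower bounds for unique sink orientations~\cite{SS2004,MS2006}.
If the algorithm had to work through both instances, then the number of queries would double with every unit of height.

A single key does not force this.
Once the algorithm has seen the key, it can go back and delete one element of the key from $G$.
This removes the second instance at once, and it is unlikely to affect the keys at greater heights.

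\subparagraph*{Thresholds.}
We therefore follow the first instance by $M_j$ further instances, each with its own key (Definition~\ref{def:tree}).
A key lies in $G$ with probability $\mu(G) = (|G|/n)^s$, so the property of containing one of these keys has a sharp threshold at $\mu(G) \approx 1/M_j$.
Such random monotone formulas, with many terms of equal width, go back to Talagrand~\cite{Talagrand1996}.
We let $M_j$ decrease by a large factor $\lambda$ with every unit of height.
A set that is large enough to contain an unseen key at height $j$ then contains some key of every instance of smaller height, even if the algorithm has tried to avoid them (Lemmas~\ref{lem:miss} and~\ref{lem:lucky}).
Since the oracle always returns the first available set, it shows a new key at height $j$ only after the algorithm has gone through an instance of height $j - 1$ (Lemma~\ref{lem:step}).

\subparagraph*{Choosing the parameters.}
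For a bound of about $2^m$ queries, we use $m$ heights.
The thresholds have to withstand $2^m$ attempts, which needs $\log \lambda = \Theta(m)$.
All of them must lie between the values $(d/n)^s$ and $1$ that $\mu$ takes on sets of sizes $d$ and $n$, which needs $m \cdot \log \lambda \le s \cdot \log(n/d)$.
Finally, a good set is a union of up to $m$ keys, which needs $ms \le d$.
These three conditions allow $m^3 = \Theta(d \cdot \log(n/d))$, as in Theorem~\ref{thm:main}.
For Theorem~\ref{thm:small}, we use keys of one element and many more heights, but we nest at most $d$ keys.

\section{Preliminaries}
\label{sec:preliminaries}

\subparagraph*{Notation.}
Logarithms are binary, and $\ln$ is the natural logarithm.
For integers $a$ and $b$, we write $[a, b] \coloneqq \{a, \ldots, b\}$ and $[b] \coloneqq [1, b]$.
Throughout the paper, $H$ is a set of $n$ elements, $d \in [n]$, and
\begin{equation*}
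  L \coloneqq \lceil \log(n + 1) \rceil\enspace.
\end{equation*}
A subset of $H$ is \emph{small} if it has at most $d$ elements.
There are at most $(n + 1)^d$ small sets.
For $j, b \ge 0$, we write $\binom{j}{\le b} \coloneqq \sum_{i = 0}^{b} \binom ji$.
This number is $1$ if $j = 0$ or $b = 0$, and otherwise
\begin{equation}
\label{eq:pascal}
  \binom{j}{\le b} = \binom{j - 1}{\le b} + \binom{j - 1}{\le b - 1}\enspace.
\end{equation}

\subparagraph*{Abstract optimisation problems.}
We follow the convention that smaller means better.

\begin{definition}[AOPs~\cite{Gartner1995}]
\label{def:aop}
An \emph{AOP} is a triple $(H, \prec, \Phi)$, where $\prec$ is a total order on the subsets of $H$ and $\Phi$ is a map as follows.
For $G \subseteq H$, let $\opt(G)$ be the least subset of $G$.
For all $F \subseteq G \subseteq H$, the set $\Phi(F, G)$ is a subset of $G$, it equals $F$ if $F = \opt(G)$, and it satisfies $\Phi(F, G) \prec F$ otherwise.
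The AOP has \emph{dimension at most $d$} if $\emptyset \prec F$ for every set $F$ that is not small.
\end{definition}

An algorithm is given $H$ and $d$.
A \emph{query} is any pair $F \subseteq G \subseteq H$, and it is answered by $\Phi(F, G)$.
The set $F$ need not have been returned before.
The algorithm \emph{solves} the AOP if it outputs $\opt(H)$.
By Markov's inequality, an algorithm that always solves the AOP and makes $q$ queries in expectation shows that $R(n, d) \le 2q$.
So our lower bounds also hold, up to a factor of two, for the expected number of queries.

\section{Key trees}
\label{sec:trees}

Throughout Sections~\ref{sec:trees} to~\ref{sec:counting}, $h$, $k$, $s$ and $Q$ are positive integers.
They are the number of heights, the largest number of nested keys, the size of a key and the number of queries.
We set
\begin{equation}
\label{eq:constants}
  A \coloneqq 6dLQ \qquad\text{and}\qquad \lambda \coloneqq 48 A h^2 Q^2 = 288\, d L h^2 Q^3,
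\end{equation}
and we assume that
\begin{equation}
\label{eq:conditions}
  ks \le d \qquad\text{and}\qquad \lambda^h \le (n/d)^s\enspace.
\end{equation}
The \emph{weight} of a set $G \subseteq H$ is $\mu(G) \coloneqq (|G|/n)^s$.
For $j \in [0, h]$, we define the threshold $\mu_j \coloneqq \lambda^{j - h}$ and the integer $M_j \coloneqq A/\mu_j$.
By~\eqref{eq:conditions}, every small set has weight at most $\mu_0$.

\begin{definition}[Key trees]
\label{def:tree}
The \emph{key tree} is an ordered rooted tree in which every node has a \emph{height} and a \emph{budget}.
The root has height $h$ and budget $k$.
A node is a leaf if its height or its budget is zero.
Every other node, of height $j$ and budget $b$, is an \emph{inner node} and has $1 + M_j$ children of height $j - 1$.
The first child is \emph{free} and has budget $b$.
The other $M_j$ children are \emph{locked} and have budget $b - 1$.

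Every locked node $w$ has a \emph{key} $\key(w) \subseteq H$, which is the set of the outcomes of $s$ independent uniform draws from $H$.
The keys of different nodes are independent.
\end{definition}

Only the keys are random, and the shape of the tree is fixed (Figure~\ref{fig:tree}).
For every set $G \subseteq H$ and every locked node $w$, the event $\key(w) \subseteq G$ has probability $\mu(G)$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[dot/.style={circle,fill,inner sep=1.6pt}]
  \node[dot,label=above:{$(j, b)$}] (v) at (0,0) {};
  \foreach \x/\name in {-4.5/a, -1/b, 4.5/c} {
    \node[dot] (\name) at (\x,-1.2) {};
    \draw (\x,-1.2) -- ++(-1.35,-1.5) -- ++(2.7,0) -- cycle;
  }
  \draw (v) -- (a);
  \draw[dashed] (v) -- (b);
  \draw[dashed] (v) -- (c);
  \node[font=\small] at (-4.5,-2.45) {$(j - 1, b)$};
  \node[font=\small] at (-1,-2.45) {$(j - 1, b - 1)$};
  \node[font=\small] at (4.5,-2.45) {$(j - 1, b - 1)$};
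  \node at (1.75,-2) {$\cdots$};
\end{tikzpicture}
\caption{An inner node of height $j$ and budget $b$. The solid edge leads to its free child, and the dashed edges lead to its $M_j$ locked children. Leaves further to the right give better sets.}
\label{fig:tree}
\end{figure}

For a node $v$, let $K(v)$ be the union of the keys on the path from the root to $v$, including the key of $v$ if $v$ is locked.
The path has at most $k$ locked nodes, so $K(v)$ is small by~\eqref{eq:conditions}.
A set $G$ \emph{opens} $v$ if $K(v) \subseteq G$.
We order the leaves from left to right.
The first leaf below a node $v$ is reached from $v$ through free children only, so it is opened by every set that opens $v$.
In particular, every set opens the first leaf of the tree.

For $F \subseteq G \subseteq H$, let $\lst(F)$ be the last leaf that $F$ opens.
Let $\nxt(F, G)$ be the first leaf after $\lst(F)$ that $G$ opens, and let $\nxt(F, G) \coloneqq \lst(F)$ if there is no such leaf.

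\begin{definition}[The AOP of a key tree]
\label{def:instance}
In the order $\prec$, all small sets precede all other sets.
For small sets $F$ and $F'$, we let $F \prec F'$ if $\lst(F)$ comes after $\lst(F')$, or if $\lst(F) = \lst(F')$ and $|F| < |F'|$.
The remaining ties are broken in a fixed way.
The oracle is
\begin{equation*}
  \Phi(F, G) \coloneqq
  \begin{cases}
    K(\nxt(F, G)) & \text{if $F$ is small,}\\
    \emptyset & \text{otherwise.}
  \end{cases}
\end{equation*}
\end{definition}

\begin{lemma}
\label{lem:valid}
For every choice of the keys, $(H, \prec, \Phi)$ is an AOP of dimension at most $d$.
Every $G \subseteq H$ satisfies $\opt(G) = K(\lst(G))$ and $\lst(\opt(G)) = \lst(G)$.
\end{lemma}
\begin{proof}
Let $\ell \coloneqq \lst(G)$.
No subset of $G$ opens a leaf after $\ell$.
Hence a set $F \subseteq G$ satisfies $\lst(F) = \ell$ if and only if it contains $K(\ell)$.
Since $K(\ell)$ is a small subset of $G$, it is the least subset of $G$, and $\lst(K(\ell)) = \ell$.

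Now let $F \subseteq G$.
If $F$ is not small, then $\Phi(F, G) = \emptyset \prec F$, which also gives the bound on the dimension.
So let $F$ be small.
If $\lst(F) = \ell$, then $\Phi(F, G) = K(\ell) = \opt(G)$, which is a valid answer whether or not $F = \opt(G)$.
Otherwise, $\nxt(F, G)$ comes after $\lst(F)$.
The set $\Phi(F, G)$ is a small subset of $G$ that opens this leaf, so $\Phi(F, G) \prec F$.
\end{proof}

\section{Misses and lucky nodes}
\label{sec:events}

In this section and the next, $\alg$ is a deterministic algorithm that makes at most $Q - 1$ queries, and we run it on the AOP of the random key tree.
We first bring $\alg$ into a normal form, without lowering its probability of success.
A query whose first set is not small has the answer $\emptyset$ for all keys, so we omit it.
An output that is not small is wrong, so we replace it by $\emptyset$.
We then add queries $(\emptyset, \emptyset)$ until there are exactly $Q - 1$, and one last query $(F, F)$, where $F$ is the output.
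So $\alg$ makes queries $(F_t, G_t)$ for $t \in [Q]$, every $F_t$ is small, and the output is $F_Q$.

\begin{definition}[Known nodes]
\label{def:known}
For $t \in [0, Q]$, let $\known_t$ be the smallest set of nodes that contains the root and the leaves $\lst(F_i)$ and $\nxt(F_i, G_i)$ for all $i \in [t]$, and that is closed under taking parents and free children.
We call these nodes \emph{known} after $t$ queries.
\end{definition}

The known nodes serve only the analysis, and the algorithm is not told them.
Two things can go wrong: a heavy set may avoid all keys of the children of a node, and a light set may contain a key that is not yet known.

\begin{definition}[Misses and lucky nodes]
\label{def:bad}
Let $t \in [Q]$, and let $v$ be an inner node of height $j$.
\begin{itemize}
  \item Query $t$ \emph{misses} $v$ if $\mu(G_t) \ge \mu_j$ and $G_t$ contains the key of no locked child of $v$.
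  \item A locked child $w$ of $v$ is \emph{lucky} at query $t$ if $v \in \known_{t - 1}$, $w \notin \known_{t - 1}$, and some $X \in \{F_t, G_t\}$ satisfies $\mu(X) \le \mu_{j - 1}$ and $\key(w) \subseteq X$.
\end{itemize}
The run is \emph{regular} if no query misses a node and no node is lucky at any query.
\end{definition}

\begin{lemma}
\label{lem:miss}
The probability that some query misses some node is at most $1/8$.
\end{lemma}
\begin{proof}
We take a union bound over all queries that $\alg$ could make and over all inner nodes.
Every answer is a small set, and every query is determined by the earlier answers.
So the sets $G_t$ belong to a family $\mathcal{G}$ that does not depend on the keys and has at most $\sum_{i = 0}^{Q - 1} (n + 1)^{di} \le (n + 1)^{dQ}$ members.

An inner node is determined by its height and by the heights and the positions among their siblings of the at most $k$ locked nodes on its path from the root.
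So there are at most $h \cdot (hM_1 + 1)^k$ inner nodes.
By~\eqref{eq:constants} and~\eqref{eq:conditions},
\begin{equation*}
  h \le hM_1 + 1 = hA\lambda^{h - 1} + 1 \le \lambda^h \le n^s,
\end{equation*}
and hence this number is at most $n^{s + ks} \le n^{2d}$.

Fix an inner node $v$ of height $j$ and a set $G \in \mathcal{G}$ with $\mu(G) \ge \mu_j$.
The probability that $G$ contains none of the $M_j$ keys of the children of $v$ is at most $(1 - \mu_j)^{M_j} \le e^{-A}$.
Since $Q + 2 \le 3Q$ and $\ln(n + 1) \le L$, the probability of a miss is at most
\begin{equation*}
  (n + 1)^{d(Q + 2)} \cdot e^{-A} \le e^{3dLQ - 6dLQ} \le e^{-3} < \frac18\enspace.\qedhere
\end{equation*}
\end{proof}

For lucky nodes, such a union bound is too weak.
We cannot treat an unknown key as uniformly random either, since the answers show that it is not contained in certain sets.
We instead compare the run with one in which the node does not exist.

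\begin{lemma}
\label{lem:lucky}
The probability that some node is lucky at some query is at most $1/8$.
\end{lemma}
\begin{proof}
Fix an inner node $v$ of height $j$ and a locked child $w$ of $v$.
Delete $w$ and its descendants from the tree, and keep all other keys.
The maps $\lst$, $\nxt$ and $\Phi$ are defined for this tree as before, and we call the run of $\alg$ on it the \emph{pruned run}.
Let $\known^w$ be its set of known nodes after $Q$ queries.
The pruned run does not depend on $\key(w)$.

We first show that, if $w \notin \known_t$, then both runs have the same first $t$ queries, with the same leaves $\lst(F_i)$ and $\nxt(F_i, G_i)$ and the same answers.
Let $i \in [t]$, and suppose that this holds for the first $i - 1$ queries.
Then both runs make the same query $(F_i, G_i)$.
Since $\known_t$ is closed under taking parents, neither $\lst(F_i)$ nor $\nxt(F_i, G_i)$ has been deleted.
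Deleting other leaves changes neither the last leaf that $F_i$ opens nor the first later leaf that $G_i$ opens, and it does not create such a later leaf.
So both leaves, and hence the answer, are the same in the pruned run.

This has two consequences.
First, $v \in \known^w$ implies $v \in \known_Q$.
Indeed, if $w \notin \known_Q$, then $\known^w = \known_Q$, and if $w \in \known_Q$, then its parent $v$ is in $\known_Q$ as well.
Second, suppose that $w$ is lucky at query $t$.
Then $w \notin \known_{t - 1}$, so the pruned run also knows $v$ and also makes the query $(F_t, G_t)$.
Hence $v \in \known^w$, and $\key(w)$ is contained in a set of weight at most $\mu_{j - 1}$ among the $2Q$ sets of the queries of the pruned run.
Conditioning on all keys other than $\key(w)$, we obtain
\begin{equation*}
  \Pr[w \text{ is lucky at some query}] \le 2Q\mu_{j - 1} \cdot \Pr[v \in \known^w] \le 2Q\mu_{j - 1} \cdot \Pr[v \in \known_Q]\enspace.
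\end{equation*}

We now sum over all inner nodes $v$ and their locked children.
Since $M_j \mu_{j - 1} = A/\lambda$, the probability of a lucky node is at most $2QA/\lambda$ times the expected number of inner nodes in $\known_Q$.
Every locked node in $\known_Q$ lies on the path from the root to one of the $2Q$ leaves of Definition~\ref{def:known}, so there are at most $2Qh$ of them.
Every node in $\known_Q$ is reached from one of these nodes or from the root through free children only, and each such path has at most $h$ inner nodes.
So $\known_Q$ has at most $(2Qh + 1)h \le 3Qh^2$ inner nodes, and the probability is at most $6Ah^2Q^2/\lambda = 1/8$.
\end{proof}

\section{Counting locked nodes}
\label{sec:counting}

We now show that a regular run learns at most one locked node per query, and that it has to learn many of them.
Call a node $u$ \emph{finished} if $\known_Q$ contains a leaf that is reached from $u$ through locked children only.
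This includes the case that $u$ is itself a leaf in $\known_Q$.
Every finished node belongs to $\known_Q$.

\begin{lemma}
\label{lem:step}
Suppose that the run is regular, and let $t \in [Q]$.
Then $\known_t \setminus \known_{t - 1}$ contains at most one locked node.
If it contains a locked node $w$, then some sibling of $w$ belongs to $\known_{t - 1}$ and is finished.
\end{lemma}
\begin{proof}
Let $\ell \coloneqq \lst(F_t)$ and $\ell' \coloneqq \nxt(F_t, G_t)$.
We first show that $\ell \in \known_{t - 1}$.
Otherwise, consider the first node outside $\known_{t - 1}$ on the path from the root to $\ell$.
Its parent is in $\known_{t - 1}$, so it is not a free child, and hence it is locked.
Its key is contained in $K(\ell) \subseteq F_t$, and $\mu(F_t) \le \mu_0$ since $F_t$ is small.
So this node is lucky, a contradiction.

If $\ell' = \ell$, then $\known_t = \known_{t - 1}$, and we are done.
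Otherwise, let $v$ be the lowest common ancestor of $\ell$ and $\ell'$, let $j$ be its height, and let $u$ and $w$ be its children on the paths to $\ell$ and to $\ell'$.
Both $v$ and $u$ belong to $\known_{t - 1}$.
The child $w$ comes after $u$, so it is locked.
The set $G_t$ opens $w$, so it opens the first leaf below $w$, and this leaf is $\ell'$ by the definition of $\nxt$.
Hence $\ell'$ is reached from $w$ through free children only, and no locked node other than $w$ can be new.

Suppose that $w$ is new.
We have $\key(w) \subseteq G_t$, and $w$ is not lucky, so $\mu(G_t) > \mu_{j - 1}$.
We claim that $\ell$ is reached from $u$ through locked children only, so that $u$ is finished.
Otherwise, the path from $u$ to $\ell$ goes from some inner node $v'$ to its free child.
The height of $v'$ is at most $j - 1$, and query $t$ does not miss $v'$, so $v'$ has a locked child $w'$ with $\key(w') \subseteq G_t$.
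Since also $K(v') \subseteq K(\ell) \subseteq F_t \subseteq G_t$, the set $G_t$ opens $w'$ and the first leaf below $w'$.
This leaf comes after $\ell$, as $\ell$ is below the free child of $v'$, and it comes before $\ell'$, as it is below $u$.
This contradicts the definition of $\ell'$.
\end{proof}

\begin{lemma}
\label{lem:count}
Suppose that the run is regular, and let $v$ be a finished node of height $j$ and budget $b$.
Then $\known_Q$ contains at least $\binom{j}{\le b} - 1$ locked proper descendants of $v$.
\end{lemma}
\begin{proof}
We use induction on $j$.
If $v$ is a leaf, then the bound is zero.
So let $v$ be an inner node.
Since $v$ is finished, it has a finished locked child $w$, and $w \in \known_Q$.

The set $\known_0$ has no locked nodes, so there is a first query $t$ after which some locked child of $v$ is known.
By Lemma~\ref{lem:step}, some child of $v$ belongs to $\known_{t - 1}$ and is finished.
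By the choice of $t$, this is the free child of $v$.

We apply the induction hypothesis to the free child and to $w$, whose subtrees are disjoint, and we also count $w$ itself.
By~\eqref{eq:pascal}, this gives
\begin{equation*}
  \left(\binom{j - 1}{\le b} - 1\right) + \left(\binom{j - 1}{\le b - 1} - 1\right) + 1 = \binom{j}{\le b} - 1
\end{equation*}
locked proper descendants of $v$ in $\known_Q$.
\end{proof}

Both lower bounds will follow from the next statement.

\begin{proposition}
\label{prop:lower}
Let $h$, $k$, $s$ and $Q$ be positive integers that satisfy~\eqref{eq:conditions}, with $\lambda$ as in~\eqref{eq:constants}.
If $Q \le \binom{h}{\le k} - 2$, then $R(n, d) \ge Q$.
\end{proposition}
\begin{proof}
Let $\alg$ be a deterministic algorithm with at most $Q - 1$ queries, brought into the normal form of Section~\ref{sec:events}.
Suppose that its run is regular and that $F_Q = \opt(H)$.
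By Lemma~\ref{lem:valid}, $\lst(F_Q) = \lst(H)$, which is the last leaf of the tree.
This leaf belongs to $\known_Q$ and is reached from the root through locked children only, so the root is finished.
By Lemma~\ref{lem:count}, $\known_Q$ has at least $\binom{h}{\le k} - 1 > Q$ locked nodes.
But it has at most $Q$ of them by Lemma~\ref{lem:step}.
So $\alg$ fails in every regular run, and by Lemmas~\ref{lem:miss} and~\ref{lem:lucky} it succeeds with probability at most $1/4$.

We conclude by Yao's principle~\cite{Yao1977}.
A randomised algorithm with at most $Q - 1$ queries is a distribution over such deterministic algorithms.
So there is a choice of the keys for which it succeeds with probability at most $1/4$, and this choice gives an AOP of dimension at most $d$ by Lemma~\ref{lem:valid}.
\end{proof}

\section{An algorithm for small dimensions}
\label{sec:algorithm}

In this section, $(H, \prec, \Phi)$ is an arbitrary AOP of dimension at most $d$.
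We use the enforced elements of Matou\v{s}ek, Sharir and Welzl~\cite{MSW1996}, and the backwards analysis of Seidel~\cite{Seidel1991}.

\begin{definition}[Enforced elements]
\label{def:enforced}
For $F \subseteq G \subseteq H$, let $E(F, G)$ be the intersection of all sets $X \subseteq G$ with $X \preceq F$.
For $r \in [d]$, the pair $(F, G)$ is \emph{$r$-bounded} if $F \preceq \emptyset$ and $|E(F, G)| \ge d - r$.
\end{definition}

The pair $(\emptyset, H)$ is $d$-bounded.
If $(F, G)$ is $r$-bounded, then every $X \subseteq G$ with $X \preceq F$ is small, so it consists of $E(F, G)$ and of at most $r$ further elements.
This applies in particular to $F$.

For $B \subseteq G$, the procedure $\textsc{Descend}(B, G)$ replaces $B$ by $\Phi(B, G)$ until $B$ no longer changes, and then returns $B = \opt(G)$.
It makes at most one query more than there are subsets of $G$ that precede the initial set $B$.

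\begin{algorithm}[ht]
\caption{$\textsc{Solve}(F, G, r)$.}
\label{algo:solve}
\begin{algorithmic}[1]
  \Require An integer $r \in [d]$ and an $r$-bounded pair $(F, G)$.
  \Ensure The set $\opt(G)$.
  \State Let $e_1, \ldots, e_N$ be a uniformly random ordering of $G \setminus F$, and let $G_i \coloneqq F \cup \{e_1, \ldots, e_i\}$
  \State $a \gets 0$ and $B \gets \textsc{Descend}(F, G_0)$ \label{line:start}
  \While{$a < N$}
    \If{$r = 1$}
      \State $i \gets \min\{2a + 1, N\}$ and $B \gets \textsc{Descend}(B, G_i)$ \label{line:double}
    \Else
      \State Find the least $i \in [a + 1, N]$ with $\Phi(B, G_i) \ne B$ by binary search \label{line:search}
      \If{there is no such $i$} \Return $B$ \EndIf
      \State $B \gets \textsc{Solve}(\Phi(B, G_i), G_i, r - 1)$ \label{line:call}
    \EndIf
    \State $a \gets i$
  \EndWhile
  \State \Return $B$
\end{algorithmic}
\end{algorithm}

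\begin{lemma}
\label{lem:solve}
Algorithm~\ref{algo:solve} returns $\opt(G)$ after at most $(4dL)^r$ queries in expectation.
\end{lemma}
\begin{proof}
Let $E \coloneqq E(F, G)$.
We use induction on $r$, and we maintain that $B = \opt(G_a)$ at the start of every round of the loop.
Line~\ref{line:start} establishes this with at most $2^r$ queries, since every set that it visits lies between $E$ and $F$.

Let $r = 1$.
There are at most $L$ rounds, and we bound the cost of line~\ref{line:double}.
A subset of $G_i$ that precedes $B$ precedes $F$ and is not contained in $G_a$.
So it is $E \cup \{e_j\}$ for some $j \in [a + 1, i]$, and it precedes the sets $E \cup \{e_1\}, \ldots, E \cup \{e_a\}$.
For a fixed $j$, the latter has probability $1/(a + 1)$ by symmetry.
Since $i - a \le a + 1$, a round makes at most two queries in expectation.
The total is at most $2 + 2L \le 4dL$.

Let $r \ge 2$.
For $i \ge a$, we have $\Phi(B, G_i) \ne B$ if and only if $\opt(G_i) \prec B$.
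This condition is monotone in $i$, so line~\ref{line:search} takes at most $L$ queries.
If it finds no index, then $B = \opt(G)$.
Otherwise, $F' \coloneqq \Phi(B, G_i)$ satisfies $F' \prec B = \opt(G_{i - 1}) \preceq F$.
Every $X \subseteq G_i$ with $X \preceq F'$ therefore contains both $E$ and $e_i \notin E$.
So $(F', G_i)$ is $(r - 1)$-bounded, and line~\ref{line:call} returns $\opt(G_i)$.

A recursive call is made for the index $i$ only if $e_i \in \opt(G_i)$.
Given the set $G_i$, the element $e_i$ is uniform among the $i$ elements of $G_i \setminus F$, and at most $r$ of them belong to $\opt(G_i)$.
So the expected number of recursive calls is at most $\sum_{i = 1}^{n} r/i \le dL$.
There is at most one binary search more than there are recursive calls.
With $P \coloneqq (4dL)^{r - 1}$, which is at least $2^r$ and at least $L + 1$, the expected number of queries is at most
\begin{equation*}
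  2^r + L + dL \cdot (L + 1 + P) \le 2P + 2dL \cdot P \le (4dL)^r\enspace.\qedhere
\end{equation*}
\end{proof}

\section{Finishing the proofs}
\label{sec:proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $\Lambda \coloneqq \log(n/d)$ and $m \coloneqq \lfloor \frac12 (d\Lambda)^{1/3} \rfloor$.
Since $1 \le \Lambda \le d^2$, we have $\frac12 d^{1/3} - 1 \le m \le d$, and $m \ge 2$ for large $d$.
We apply Proposition~\ref{prop:lower} with
\begin{equation*}
  h \coloneqq m, \qquad k \coloneqq m, \qquad s \coloneqq \lfloor d/m \rfloor \qquad\text{and}\qquad Q \coloneqq 2^m - 2 = \binom{h}{\le k} - 2\enspace.
\end{equation*}
Then $ks \le d$, and it remains to check the second condition of~\eqref{eq:conditions}.
Since $L \le d^2 + \log d + 1$,
\begin{equation*}
  \log \lambda \le 3m + \log(288\, dLm^2) = 3m + \mathcal{O}(\log d),
\end{equation*}
which is at most $4m$ for large $d$.
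On the other hand, $s \ge d/(2m)$ and $d\Lambda \ge 8m^3$, so $s\Lambda \ge 4m^2 \ge h \cdot \log \lambda$.
Hence $\lambda^h \le (n/d)^s$, and $R(n, d) \ge 2^m - 2$.

For general AOPs, we take $d \coloneqq \lfloor n/2 \rfloor$, which gives $R(n, n) \ge R(n, d) \ge 2^{\Omega(n^{1/3})}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:small}]
The upper bound follows from Lemma~\ref{lem:solve}, applied to the pair $(\emptyset, H)$ with $r = d$, and from Markov's inequality.

For the lower bound, we apply Proposition~\ref{prop:lower} with
\begin{equation*}
  h \coloneqq \left\lfloor \frac{\log(n/d)}{7d \cdot \log\log n} \right\rfloor, \qquad k \coloneqq d, \qquad s \coloneqq 1 \qquad\text{and}\qquad Q \coloneqq \binom{h}{\le d} - 2\enspace.
\end{equation*}
Since $d \le (\log n)^{1/3}$, for large $n$ we have
\begin{equation*}
  2d \le \frac{\log n}{8d \cdot \log\log n} \le h \le \log n - 1 \qquad\text{and}\qquad 288\, dL \le (\log n)^2\enspace.
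\end{equation*}
So $1 \le Q \le (h + 1)^d \le (\log n)^d$, and~\eqref{eq:constants} gives $\lambda \le (\log n)^{3d + 4} \le (\log n)^{7d}$.
Hence $\lambda^h \le n/d$, and~\eqref{eq:conditions} holds.
Finally, since $h/d \ge 2$,
\begin{equation*}
  R(n, d) \ge Q \ge \binom hd - 1 \ge \left(\frac hd\right)^d - 1 \ge \left(\frac{h}{2d}\right)^d \ge \left(\frac{\log n}{16d^2 \cdot \log\log n}\right)^d\enspace.\qedhere
\end{equation*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{Fearnley2026}
J.~Fearnley.
How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time.
arXiv:2612.02217, 2026.

\bibitem{FHZ2011}
O.~Friedmann, T.~D. Hansen and U.~Zwick.
Subexponential lower bounds for randomized pivoting rules for the simplex algorithm.
In \emph{Proc.\ STOC}, pages 283--292, 2011.

\bibitem{Gartner1995}
B.~G\"artner.
A subexponential algorithm for abstract optimization problems.
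\emph{SIAM Journal on Computing}, 24(5):1018--1035, 1995.

\bibitem{Kalai1992}
G.~Kalai.
A subexponential randomized simplex algorithm.
In \emph{Proc.\ STOC}, pages 475--482, 1992.

\bibitem{Matousek1994}
J.~Matou\v{s}ek.
Lower bounds for a subexponential optimization algorithm.
\emph{Random Structures \& Algorithms}, 5(4):591--607, 1994.

\bibitem{MSW1996}
J.~Matou\v{s}ek, M.~Sharir and E.~Welzl.
A subexponential bound for linear programming.
\emph{Algorithmica}, 16:498--516, 1996.

\bibitem{MS2006}
J.~Matou\v{s}ek and T.~Szab\'o.
\textsc{Random Edge} can be exponential on abstract cubes.
\emph{Advances in Mathematics}, 204(1):262--277, 2006.

\bibitem{OpenAI2026}
OpenAI.
Strongly polynomial linear programming.
Preprint, 2026.

\bibitem{SS2004}
I.~Schurr and T.~Szab\'o.
Finding the sink takes some time: an almost quadratic lower bound for finding the sink of unique sink oriented cubes.
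\emph{Discrete \& Computational Geometry}, 31:627--642, 2004.

\bibitem{Seidel1991}
R.~Seidel.
Small-dimensional linear programming and convex hulls made easy.
\emph{Discrete \& Computational Geometry}, 6:423--434, 1991.

\bibitem{Talagrand1996}
M.~Talagrand.
How much are increasing sets positively correlated?
\emph{Combinatorica}, 16(2):243--258, 1996.

\bibitem{Yao1977}
A.~C.-C. Yao.
Probabilistic computations: toward a unified measure of complexity.
In \emph{Proc.\ FOCS}, pages 222--227, 1977.

\end{thebibliography}

\end{document}
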